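\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title[The Golod--Shafarevich criterion for a fixed number of generators]
{The Golod--Shafarevich Criterion is Asymptotically Sharp for $p$-Groups with a Fixed Number of Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fix $d\geq 2$ and $\varepsilon>0$, and let $(r_i)$ be non-negative integers which vanish for $i<k_0(d,\varepsilon)$. We prove that if $1-dt+(1-\varepsilon)\sum r_it^i>0$ on $(0,1)$, then for every prime $p$ some finite $p$-group has a pro-$p$ presentation with $d$ generators and at most $r_i$ relators of each degree $i$. In particular, the least number of relators of degree $\geq k$ which define a finite $p$-group on $d$ generators is $(1+o(1))\,d^k/(ek)$ as $k\to\infty$.
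\end{abstract}

\maketitle

\section{Introduction}\label{intro}

How many relations are needed to make a pro-$p$ group finite? The question has been studied since 1964, when Golod and Shafarevich \cite{GS} gave a lower bound and used it to solve the class field tower problem. In the form it took after the work of Vinberg and Koch (see \cite{Vi}, \cite{Ko} and the survey \cite{Er}), their theorem says that a presentation of a finite $p$-group with $d$ generators and $r_i$ relators of degree $i$ in the Zassenhaus filtration satisfies
\begin{equation}\label{GSineq}
1-dt+\sum_i r_it^i>0\qquad\text{for } 0<t<1 .
\end{equation}

The inequality is used in two different ways. In the first, $d$ is large and one only knows that the relators have degree at least $2$; one concludes that there are more than $d^2/4$ of them. In the second, $d$ is fixed, often equal to $2$, and one exploits the depth of the relators. This is how infinite torsion groups are constructed (see \cite{Er}), and how class field towers of small rank are studied (see \cite{Mc}).

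The published results on the sharpness of \eqref{GSineq} that we know of all concern the first situation. Here we treat the second. We show that, once all the relators are deep enough, \eqref{GSineq} is the only restriction on the numbers $r_i$, up to a factor $1+\varepsilon$ (see Theorem \ref{mainTHM}).

The proof takes place in the free Lie ring and has three ingredients. The first makes up for the shortage of generators. We choose many Lie elements, called markers, whose leading words never overlap, and we treat them as additional letters. Sets of words of this kind come from coding theory (\cite{Gi}, \cite{Le}), and Anick \cite{An} used them to study Hilbert series.

The second ingredient goes back to the \emph{Erh\"ohungssysteme} of Wisliceny (\cite{W1}, \cite{W2}; see also \cite{IS1}), in which a quadratic relation joins monomials whose indices span non-overlapping intervals. We sort the markers into levels and attach an interval of levels to each bracket of a certain shape. A relation is then a sum of brackets with disjoint intervals.

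The third ingredient shows that these relations force nilpotency. We divide a homogeneous component of high degree into pieces according to the markers which occur, and we order the pieces by a concave function. A given relation has different leading terms on different pieces, so it does the work of many monomial relations. For this to happen its terms must carry suitable weights. We obtain the weights from counters stored in the markers themselves. All coefficients are therefore equal to $1$, and the same relations work for every prime.

The simplest case is that of a single degree. Let $r_p(d,k)$ be the least number of relators, all of degree $\geq k$, in a pro-$p$ presentation of a finite group on $d$ generators. For $k\geq3$, taking $t=k/(d(k-1))$ in \eqref{GSineq} gives the classical bound
\begin{equation}\label{kochbound}
r_p(d,k)>\frac{(k-1)^{k-1}}{k^k}\,d^k ,
\end{equation}
whose right side is asymptotic to $d^k/(ek)$ as $k\to\infty$. In the opposite direction the following is known.

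\medskip\noindent $a)$ Kostrikin \cite{Kos} constructed finite $p$-groups with about $d^2/3$ relators. Wisliceny \cite{W1} showed that $r_p(d,2)/d^2\to1/4$ as $d\to\infty$, for $p$ odd.

\medskip\noindent $b)$ For quadratic associative algebras the constant $1/4$ is attained in \cite{W2}. Iyudu and Shkarin improved the error term \cite{IS1} and treated a prescribed index of nilpotency \cite{IS2}.

\medskip\noindent $c)$ For fixed $d$, killing all basic commutators of weight $k$ and a power of each generator gives $r_p(d,k)\leq(1+o(1))\,d^k/k$. This exceeds \eqref{kochbound} by a factor $e$, and we know of no better published bound.

\medskip
Our result, Theorem \ref{mainTHM}, allows an arbitrary mixture of large degrees:

\medskip\noindent
\emph{Given $d\geq2$ and $0<\varepsilon<1$, there is a $k_0$ such that, if $r_i=0$ for $i<k_0$ and
$$1-dt+(1-\varepsilon)\sum_i r_it^i>0\qquad\text{for } 0<t<1,$$
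then for every prime $p$ there is a finite $p$-group presented by $d$ generators and at most $r_i$ relators of each degree $i$.}

\medskip
It follows (Corollary \ref{onedegree}) that $r_p(d,k)=(1+o(1))\,d^k/(ek)$ for every fixed $d\geq2$. The analogous statement for nilpotent Lie rings is Theorem \ref{mainTHM2}. We have not tried to optimize $k_0$, and we do not determine $r_p(d,k)$ exactly.

\section{Preliminaries, Notation}\label{prelims}

Throughout, $X$ is an ordered set of $d\geq2$ \emph{letters}, a \emph{word} is a word in $X$, and $|w|$ is the length of $w$. Logarithms are natural.

\begin{defn}
Let $F$ be the free pro-$p$ group on $X$, embedded in $\FF_p\langle\langle X\rangle\rangle$ by $x\mapsto1+x$. The \emph{degree} of $w\in F$ is the least degree of a term of $w-1$.
\end{defn}

All presentations of groups are pro-$p$ presentations.

\begin{thm}[Golod--Shafarevich; see {\cite[\S\S2--3]{Er}}]\label{GSthm}
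If a finite $p$-group has a presentation with $d$ generators and $r_i$ relators of degree $i$, then \eqref{GSineq} holds.
\end{thm}

Let $T=\ZZ\langle X\rangle$, and let $L=\bigoplus L_n\subset T$ be the free Lie ring on $X$. We make $L$ a right $T$-module by $z\cdot x=[z,x]$ for $x\in X$. Then $z\cdot g=[z,g]$ for all $g\in L$, and the ideals of $L$ are its $T$-submodules.

A \emph{Lyndon word} is a word which is lexicographically smaller than each of its proper rotations.

\begin{thm}[see {\cite[Theorem 5.1]{Re}}]\label{lyndon}
For each Lyndon word $w$ there is an element $[w]\in L$ which equals $w$ plus an integer combination of greater words of the same length. These elements form a basis of $L$.
\end{thm}

In particular $L_n$ is a direct summand of $T_n$. We also need the easy half of Lazard's elimination theorem.

\begin{lem}\label{lazard}
Let $g$ be a Lie monomial in a set $S$ of symbols.

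{\rm (i)} If $z\in S$ occurs in $g$, then $g$ is an integer combination of elements $z\cdot w$, where $w$ is a product of the remaining occurrences of symbols in $g$.

{\rm (ii)} Suppose that $Y\subset S$ and that some member of $Y$ occurs in $g$. Then $g$ is an integer combination of Lie monomials in elements $z\cdot w$, where $z\in Y$ and $w$ is a product of members of $S\setminus Y$. Each of these monomials involves each symbol as often as $g$ does.
\end{lem}

\begin{proof}
We may work in the free Lie ring on $S$. Part (i) follows by induction from $[g_1,g_2]=g_1\cdot g_2=-g_2\cdot g_1$. For (ii), the Lie subring generated by the elements $z\cdot w$ contains $Y$ and is stable under the derivations $[\,\cdot\,,s]$, $s\in S\setminus Y$. So it is an ideal, and it contains $g$. Now take multihomogeneous components.
\end{proof}

\begin{defn}
A \emph{code} is a finite set $\CC$ of non-empty words such that, inside any word, two distinct occurrences of members of $\CC$ are disjoint. Its \emph{mass} is $\sum_{w\in\CC}d^{-|w|}$. A word is \emph{free} if it contains no member of $\CC$; the empty word is free.
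\end{defn}

\section{Lemmata on markers and relations}\label{lemmata}

The first two lemmata provide codes and count words. They are of a standard kind (compare \cite{Gi}, \cite{Le}, \cite{GO}). After them we write down the relations, count them, and prove that they define a nilpotent Lie ring.

\begin{lem}\label{lemcode}
Let $n_1,\dots,n_m$ be non-negative integers and $A=\sum n_id^{-i}$. If $0<4d^3mA\leq1$, there is a code of Lyndon words with exactly $n_i$ members of length $i$ for each $i$.
\end{lem}

\begin{proof}
Let $s$ be the largest integer with $d^{-s-2}\geq2A$. Then $d^{-s}<2d^3A\leq1/(2m)$, so $s\geq1$. If $n_i\neq0$, then $d^{-i}\leq A$, so $i>s+2$.

Let $x$ be the least letter and $y$ another letter. Call \emph{candidates} the words $x^sywy$ in which $w$ does not contain $x^s$. Even when a candidate is read cyclically, $x^s$ occurs only at its beginning. Hence candidates are Lyndon words. Since they end in $y$, two overlapping occurrences of candidates must start at the same place. So it is enough to choose candidates of which none is a prefix of another.

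We choose them in order of increasing length. If $n_i\neq0$, the number of candidates of length $i$ is at least $(1-md^{-s})d^{i-s-2}\geq Ad^i$. At most $\sum_{i'<i}n_{i'}d^{i-i'}\leq Ad^i-n_i$ of them begin with a word already chosen.
\end{proof}

\begin{lem}\label{lemcount}
Let $\CC$ be a code of mass $A>0$ whose members have length at most $m$.

{\rm (i)} The sum of $d^{-|g|}$ over all free words $g$ is at most $1/A$.

{\rm (ii)} Let $Z_n$ be the number of occurrences of members of $\CC$ in a uniformly random word of length $n$. For $0\leq\xi\leq1$ and $n\geq m$ we have (with $0^0=1$)
$$\mathbb E\,\xi^{Z_n}\leq\exp\bigl(-(1-\xi)A(n-m)\bigr).$$
\end{lem}

\begin{proof}
(i) If $g$ is free and $w\in\CC$, the only occurrence of a member of $\CC$ in $gw$ is the final one. So the events that a random infinite word begins with $gw$ are pairwise disjoint. Their probabilities add up to $A\sum_gd^{-|g|}$.

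(ii) The sequence $E_n=\mathbb E\,\xi^{Z_n}$ is non-increasing. If a word ends in $w\in\CC$, all the other occurrences lie before this $w$. Hence, for $n\geq m$,
$$E_n=E_{n-1}-(1-\xi)\sum_{w\in\CC}d^{-|w|}E_{n-|w|}\leq\bigl(1-(1-\xi)A\bigr)E_{n-1},$$
and the claim follows.
\end{proof}

\medskip\noindent{\bf Notation:} For the rest of this section we fix the following data.
\begin{itemize}
\item Integers $m\geq2$ and $q,N,H\geq1$. We put $\beta=H^qd^{-m}$ and $\alpha=N\beta$.
\item A code $\CC=\CC_0\sqcup\CC_1$ of mass $A$, made of Lyndon words of length at most $m$. The part $\CC_1$ consists of $qNH^q$ words of length $m$, labelled by the triples
$$(u,\nu,h)\in\{1,\dots,q\}\times\{1,\dots,N\}\times\{0,\dots,H-1\}^q .$$
\item For each pair $(u,\nu)$, an integer greater than $m$, called its \emph{type}. We write $n_i(u)$ for the number of pairs $(u',\nu)$ of type $i$ with $u'\leq u$.
\item An integer $j_i\geq0$ for each $i>m$, and one further integer $i_*>m$.
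\end{itemize}

If $w\in\CC_1$ has label $(u,\nu,h)$, we call $\mu(u,\nu,h)=[w]\in L_m$ a \emph{marker}. It has \emph{level} $u$ and \emph{counter} $h=(h_0,\dots,h_{q-1})$, and its type is that of $(u,\nu)$.

A \emph{product} is a finite string of letters and markers, which we also regard as a homogeneous element of $T$. The \emph{content} of a product, or of a Lie monomial in letters and markers, is the multiset of markers written in it. A product is \emph{reduced} if each of its runs of consecutive letters is a free word. If we replace each marker $[w]$ of a reduced product by $w$, we get a word whose occurrences of members of $\CC$ are exactly these $w$. So this word determines the reduced product.

\begin{lem}\label{lemreduce}
Every product is an integer combination of reduced products with the same content, products with strictly larger content, and elements of $T[w]T$ with $w\in\CC_0$, all of the same degree.
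\end{lem}

\begin{proof}
If a run of letters contains $w\in\CC$, write $w$ as $[w]$ minus a combination of greater words. The term with $[w]$ is of the second or third kind. The other terms have the same markers in the same places, and a lexicographically greater string of letters. So the process stops.
\end{proof}

\begin{defn}
Fix $i>m$ and write $j=j_i$.

A \emph{pattern} of type $i$ is a tuple $\pi=(u,\nu;v_1,\dots,v_j)$, where $(u,\nu)$ has type $i$ and $u\leq v_s\leq q$ for all $s$. We put $u(\pi)=u$ and $v(\pi)=\min_sv_s$, with $v(\pi)=q$ if $j=0$.

A \emph{chain} is a sequence $\pi_1,\pi_2,\dots$ of patterns of type $i$ with $u(\pi_{t+1})\geq v(\pi_t)+3$ for all $t$. Its \emph{offsets} $o_t\in\ZZ^q$ are defined by
$$o_1=0,\qquad o_{t+1}=o_t+\mathbf e_{v(\pi_t)-u(\pi_t)},$$
where $\mathbf e_0,\dots,\mathbf e_{q-1}$ is the standard basis.

A \emph{frame} $\varphi$ of type $i$ consists of free words $g_1,\dots,g_j$, pairs $(\nu_1,h^1),\dots,(\nu_j,h^j)$ in $\{1,\dots,N\}\times\{0,\dots,H-1\}^q$, and a word $y$, such that $(j+1)m+\sum|g_s|+|y|=i$. For $h\in\ZZ^q$ we put
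$$\langle\pi,h,\varphi\rangle=\mu(u,\nu,h)\cdot g_1\,\mu(v_1,\nu_1,h^1)\cdots g_j\,\mu(v_j,\nu_j,h^j)\,y\ \in L_i ,$$
read as $0$ if $h\notin\{0,\dots,H-1\}^q$.
\end{defn}

A chain has at most $q$ members, so the coordinates of its offsets lie between $0$ and $q$. If $j_i=0$, a chain has only one member.

Put $\kappa_u=\min\{q,\,q-u+3\}$, the number of levels which are at least $u-2$.

\begin{lem}\label{lemchains}
{\rm (i)} The patterns of type $i$ can be partitioned into at most $\max_{1\leq u\leq q}n_i(u)\kappa_u^{j_i}$ chains.

{\rm (ii)} There are at most $d^{i-m}(\alpha/A)^{j_i}$ frames of type $i$.
\end{lem}

\begin{proof}
(i) This is the greedy colouring of an interval graph. Go through the patterns $\pi$ in order of increasing $u(\pi)$. Append $\pi$ to an existing chain if possible, and open a new chain otherwise. Suppose that a new chain is opened at $\pi$, and let $u=u(\pi)$. Then $\pi$ and the last members of the existing chains are distinct patterns $\pi'$ with $u(\pi')\leq u$ and $v(\pi')\geq u-2$. There are at most $n_i(u)\kappa_u^{j_i}$ such patterns.

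(ii) For given $g_1,\dots,g_j$ the number of frames is at most
$$(NH^q)^jd^{\,i-(j+1)m-\sum|g_s|}=d^{i-m}\alpha^j\prod_sd^{-|g_s|}.$$
Now apply Lemma \ref{lemcount}(i).
\end{proof}

We fix such a partition for each type. Let $R\subset L$ be the finite set of the following homogeneous elements:

\smallskip
\begin{enumerate}
\item[(R1)] $[w]$, for $w\in\CC_0$;
\item[(R2)] $x\cdot g$, for a letter $x$ and a free word $g$ of length $i_*-1$;
\item[(R3)] $\mu\cdot wy$, for a marker $\mu$ of type $i$, a reduced product $w$ with fewer than $j_i$ markers and $i-2m<\deg w\leq i-m$, and a word $y$ of length $i-m-\deg w$;
\item[(R4)] $\sum_t\langle\pi_t,h+o_t,\varphi\rangle$, for a chain $(\pi_t)$ of the partition, a frame $\varphi$ of the same type, and $h\in\{-q,\dots,H-1\}^q$.
\end{enumerate}
\smallskip

By Lemma \ref{lemchains}, the number of elements (R4) of degree $i$ is at most
\begin{equation}\label{countR4}
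d^i\Bigl(1+\frac qH\Bigr)^q\ \max_{1\leq u\leq q}\ \beta\,n_i(u)\Bigl(\frac{\kappa_u\alpha}{A}\Bigr)^{j_i}.
\end{equation}

\begin{lem}[Nilpotency Lemma]\label{lemnilp}
If $J$ is the ideal of $L$ generated by $R$, then $L/J$ is nilpotent.
\end{lem}

\begin{proof}
Let $B$ be four times the largest of $i_*$ and the types, and let $n=B^{q+2}$. We show that $L_n\subset J$.

For a content $c$, let $L_n(c)$ be the span of the Lie monomials in letters and markers which have degree $n$ and content $c$. Thus $L_n(\emptyset)=L_n$, and $L_n(c)=0$ if $c$ has more than $n/m$ members. For $h\in\ZZ^q$ put $\eta(h)=\sum_sh_sB^{s+2}$. Summing over the markers $\mu(u,\nu,h)$ of $c$, with multiplicity, put
$$\omega(c)=\sum B^{-u},\qquad\eta(c)=\sum\eta(h),\qquad
\Phi(c)=n\log\Bigl(\frac{\omega(c)}n+B^{-q-2}\Bigr)+\eta(c).$$
Adding a marker to a content strictly increases $\Phi$.

Suppose that $L_n\not\subset J$. Among the contents $c$ with $L_n(c)\not\subset J$, choose one for which $\Phi(c)$ is largest. Then
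\begin{equation}\label{maximal}
L_n(c')\subset J\qquad\text{whenever }\Phi(c')>\Phi(c).
\end{equation}
We will deduce that $L_n(c)\subset J$, a contradiction.

Suppose first that $c=\emptyset$. The elements $x\cdot g$, with $g$ a word of length $n-1$, span $L_n$. By Lemma \ref{lemreduce}, (R1) and \eqref{maximal}, modulo $J$ we need only those with $g$ free. These lie in $J$ by (R2).

From now on $c\neq\emptyset$. Define $\lambda$ and the integer $a$ by
$$\lambda=\Bigl(\frac{\omega(c)}n+B^{-q-2}\Bigr)^{-1},\qquad B^a\leq\lambda<B^{a+1}.$$

\smallskip\noindent{\it Step 1. Modulo $J$, the group $L_n(c)$ is spanned by elements $\mu\cdot w\tilde w$ of content $c$, where $\mu$ is a marker of level $\leq a$, $w$ is a reduced product whose markers have level $\geq a$, $\tilde w$ is a product, and $m+\deg w\geq B$.}

\smallskip
Let $M$ be the number of markers of level $\leq a-1$ in $c$. Then
$$MB^{1-a}\leq\omega(c)\leq n/\lambda\leq nB^{-a},$$
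so $M\leq n/B$.

If $M>0$, apply Lemma \ref{lazard}(ii), taking for $Y$ the markers of level $\leq a-1$. We obtain Lie monomials with $M$ factors $\mu\cdot w$. The degrees of the factors add up to $n$, so one of them has degree at least $B$. Bring this factor to the front by Lemma \ref{lazard}(i), and expand the others into products.

If $M=0$, all markers of $c$ have level $\geq a$, and so $a\leq q$. Hence
$$\frac{\omega(c)}n>B^{-a-1}-B^{-q-2}\geq\frac12B^{-a-1}.$$
Since $c$ has at most $n/2$ members, one of them has level exactly $a$. Bring it to the front by Lemma \ref{lazard}(i), and take $\tilde w$ empty.

In both cases Lemma \ref{lemreduce}, (R1) and \eqref{maximal} allow us to take $w$ reduced.

\smallskip\noindent{\it Step 2. Choice of a relation.}

\smallskip
Let $\mu\cdot w\tilde w$ be as in Step 1, let $i$ be the type of $\mu$, and let $j=j_i$. We have $\deg w\geq i-m$. Let $w'$ be the longest initial segment of the product $w$ with $\deg w'\leq i-m$. Then $\deg w'>i-2m$. The rest of $w$ is, in $T$, a combination of words of length at least $i-m-\deg w'$. So if $w'$ has fewer than $j$ markers, then $\mu\cdot w\in J$ by (R3).

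Otherwise $(j+1)m\leq i$, and we can write
$$\mu=\mu(u,\nu,h^0),\qquad w=g_1\,\mu(v_1,\nu_1,h^1)\cdots g_j\,\mu(v_j,\nu_j,h^j)\,w'',$$
where the part before $w''$ has degree at most $i-m$. Since $u\leq a\leq v_s$ for all $s$, the tuple $(u,\nu;v_1,\dots,v_j)$ is a pattern. Say it is the member $\pi_t$ of a chain of our partition.

Take the relations (R4) for this chain, for $h=h^0-o_t$, and for the frames with the above $g_s,\nu_s,h^s$ and all possible $y$. They show that $\mu\cdot w\tilde w$ is congruent modulo $J$ to minus a sum of Lie monomials, with at most one monomial for each $t'\neq t$. The monomial for $t'$ comes from $\mu\cdot w\tilde w$ by replacing $\pi_t$ with $\pi_{t'}$ and $h^0$ with $h^0-o_t+o_{t'}$. Let $c'$ be its content. By \eqref{maximal}, it remains to prove that $\Phi(c')>\Phi(c)$.

If $j=0$ there is no such $t'$. So assume $j\geq1$; then $u(\pi_t)\leq a\leq v(\pi_t)$.

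\smallskip\noindent{\it Step 3. We have $\Phi(c')>\Phi(c)$.}

\smallskip
For a pattern $\pi=(u,\nu;v_1,\dots,v_j)$ put $\omega(\pi)=B^{-u}+\sum_sB^{-v_s}$. Since $j+1\leq B/4$,
\begin{equation}\label{omegapi}
B^{-u(\pi)}\leq\omega(\pi)\leq\tfrac14B^{1-u(\pi)}\leq\tfrac14 .
\end{equation}
We have $\omega(c')-\omega(c)=\omega(\pi_{t'})-\omega(\pi_t)$ and $\eta(c')-\eta(c)=\eta(o_{t'})-\eta(o_t)$. So in passing from $c$ to $c'$, the argument of the logarithm in $\Phi$ changes by at most $\frac14B^{-q-2}$. By the mean value theorem there is a $\lambda'$ with $\frac12B^a\leq\lambda'\leq2B^{a+1}$ such that
$$\Phi(c')-\Phi(c)=\psi_{t'}-\psi_t,\qquad\text{where }\ \psi_s=\lambda'\omega(\pi_s)+\eta(o_s).$$

Consider two consecutive members $\pi_s,\pi_{s+1}$ of the chain, and write $U=u(\pi_s)$, $V=v(\pi_s)$. By the definition of the offsets,
$$\psi_{s+1}-\psi_s=B^{V-U+2}-\lambda'\bigl(\omega(\pi_s)-\omega(\pi_{s+1})\bigr).$$
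If $s\geq t$, then $a\leq V$. By \eqref{omegapi} the subtracted term is at most
$$2B^{V+1}\cdot\tfrac14B^{1-U}<B^{V-U+2},$$
so $\psi_{s+1}>\psi_s$. If $s<t$, then $a\geq u(\pi_{s+1})\geq V+3$. By \eqref{omegapi} we have $\omega(\pi_{s+1})\leq\frac12B^{-U}$, and the subtracted term is at least
$$\tfrac12B^{V+3}\cdot\tfrac12B^{-U}>B^{V-U+2},$$
so $\psi_{s+1}<\psi_s$. Thus $\psi_s$ has a strict minimum at $s=t$, as required.
\end{proof}

\section{The main theorem}\label{mainresult}

We can now state and prove the converse to Theorem \ref{GSthm}. A divergent series of non-negative terms is read as $+\infty$.

\begin{thm}\label{mainTHM}
Let $d\geq2$ and $0<\varepsilon<1$. There is a $k_0=k_0(d,\varepsilon)$ with the following property. Let $(r_i)$ be non-negative integers with $r_i=0$ for $i<k_0$ and
\begin{equation}\label{hyp}
1-dt+(1-\varepsilon)\sum_ir_it^i>0\qquad\text{for }0<t<1 .
\end{equation}
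Then for every prime $p$ there is a finite $p$-group which has a presentation with $d$ generators and, for each $i$, at most $r_i$ relators of degree $i$.
\end{thm}

We derive it from a statement which does not involve $p$.

\begin{thm}\label{mainTHM2}
Let $d\geq2$ and $0<\varepsilon<1$, let $k_0=k_0(d,\varepsilon)$ be large enough, and let $(r_i)$ be as in Theorem \ref{mainTHM}. There is a finite set $R$ of homogeneous elements of the free Lie ring $L$ such that:

{\rm (i)} the quotient of $L$ by the ideal generated by $R$ is nilpotent;

{\rm (ii)} $R$ has at most $r_i$ elements of degree $i$, for every $i$;

{\rm (iii)} $R$ has at most $r_{i_*}-d-1$ elements of degree $i_*$, for some $i_*$.
\end{thm}

\begin{proof}
We may assume that $\varepsilon\leq1/2$. Put
$$\delta=\varepsilon/7,\qquad\sigma_i=r_id^{-i},\qquad f(z)=\sum_i\sigma_ie^{iz}.$$
Taking $t=e^z/d$ in \eqref{hyp} gives
\begin{equation}\label{hyp2}
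(1-\varepsilon)f(z)>z\qquad\text{for }0\leq z\leq1/2 .
\end{equation}
This is all that we use of \eqref{hyp}.

By compactness, \eqref{hyp2} holds for some finite partial sum of $f$. After decreasing the $r_i$, we may therefore assume that $\sum r_i$ is finite and that \eqref{hyp2} fails if any $r_i$ is decreased further. Then
\begin{equation}\label{tail}
\sum_{i\geq K}\sigma_i\leq2/K\qquad\text{for every integer }K\geq1 .
\end{equation}
Indeed, otherwise we could lower one $r_i$ with $i\geq K$ by $1$ and keep $\sum_{i\geq K}\sigma_i\geq1/K$. We would still have $f(z)\geq e^{Kz}/K\geq\max\{1/K,\,ez\}$, which implies \eqref{hyp2}.

Let $\sigma=f(0)$ and $\ell=\lceil\log(1/\sigma)\rceil$. By \eqref{hyp2} and \eqref{tail} we have $0<\sigma\leq2/k_0$, so $\ell$ is large when $k_0$ is. From here on, and in the Appendix, all estimates are for $\ell$ large in terms of $d$ and $\varepsilon$ only, and $o(\cdot)$ refers to $\ell\to\infty$. Note that $\sigma\ell^C=o(1)$ for each fixed $C$.

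We now choose the data of Section \ref{lemmata}. Set
$$m=\ell^6,\qquad q=\ell^5,\qquad H=q^3,\qquad\beta=H^qd^{-m},\qquad N=\Bigl\lfloor\frac{\sigma}{\ell\beta}\Bigr\rfloor,\qquad\alpha=N\beta,$$
$$\sigma'=\sum_{i\leq m}\sigma_i,\qquad A=\sigma'+q\alpha .$$
Since $\log\beta\leq15\ell^5\log\ell-\ell^6\log2$, we have
\begin{equation}\label{sizes}
\beta\leq\sigma^4,\qquad\frac{\sigma}{2\ell}\leq\alpha\leq\frac\sigma\ell,\qquad\frac12\sigma\ell^4\leq A\leq2\sigma\ell^4 .
\end{equation}
In particular $mA=o(1)$. So Lemma \ref{lemcode} gives a code $\CC=\CC_0\sqcup\CC_1$ of Lyndon words, of mass $A$, in which $\CC_0$ has $r_i$ words of length $i$ for each $i\leq m$ and $\CC_1$ has $qNH^q$ words of length $m$.

For $i>m$ put
$$j_i=\begin{cases}0&\text{if }i\leq1/(\sigma\ell^3),\\ \lceil(1-2\delta)Ai\rceil&\text{if }i>1/(\sigma\ell^3).\end{cases}$$
Let $i_*$ be the integer given by Lemma \ref{lemistar}.

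It remains to assign the types. For $1\leq u\leq q$ and $i>m$ put
$$b_u=A-\kappa_u\alpha=\sigma'+\max\{u-3,0\}\,\alpha,$$
$$C_i(u)=(1-4\delta)\,\sigma_i\exp\bigl((1-2\delta)\,i\,b_{\min\{u,\ell^3\}}\bigr).$$
Both are non-decreasing in $u$, and \eqref{sizes} gives
\begin{equation}\label{btop}
\tfrac13\sigma\ell^2\leq b_{\ell^3}\leq2\sigma\ell^2 .
\end{equation}
Lemma \ref{lemcapacity} shows that $\sum_{i>m}\lfloor C_i(u)/\beta\rfloor\geq uN$ for every $u$. So we can go through the pairs $(u,\nu)$ in order of increasing $u$, giving each a type $i$ which has so far been used fewer than $\lfloor C_i(u)/\beta\rfloor$ times. This ensures that
\begin{equation}\label{assigned}
\beta\,n_i(u)\leq C_i(u)\qquad\text{for all }i>m\text{ and }1\leq u\leq q .
\end{equation}

Let $R$ consist of the elements (R1)--(R4). Then (i) is Lemma \ref{lemnilp}. In a degree $i\leq m$ there are only the $r_i$ elements (R1). In a degree $i>m$ there are at most $(1-\delta)r_i$ elements, by Lemma \ref{lemtotal}. This gives (ii). It also gives (iii), because $\delta r_{i_*}\geq d+1$ by Lemma \ref{lemistar}.
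\end{proof}

\begin{proof}[Proof of Theorem \ref{mainTHM}]
Take $R$ and $i_*$ from Theorem \ref{mainTHM2}. Discard the members of $R$ which lie in $pL$, and let $J'$ be the ideal generated by the others. For large $n$ we have $(L/J')_n\otimes\FF_p=0$, and hence $(L/J')_n\otimes\ZZ_p=0$.

Write each remaining $g\in R$ as an integer combination of Lie monomials in $X$. Replacing brackets by commutators and sums by products, we obtain an element $w_g\in F$. Its expansion is $1+g$ plus higher terms, and $g\notin pT$, so $w_g$ has the same degree as $g$.

Let $G_0$ be the pro-$p$ group with generators $X$ and relators $w_g$. The graded Lie ring of its closed lower central series is a quotient of $(L/J')\otimes\ZZ_p$. So this series becomes constant. Its terms have trivial intersection, and therefore $G_0$ is nilpotent.

Finally, choose an element $w\in F$ of degree $i_*$ and a power $Q>i_*$ of $p$. Add the $d+1$ relators $w$ and $wx^Q$ ($x\in X$), all of which have degree $i_*$. The resulting pro-$p$ group is nilpotent and has finite abelianization, so it is finite. By (ii) and (iii) it has at most $r_i$ relators of each degree $i$.
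\end{proof}

\begin{cor}\label{onedegree}
For fixed $d\geq2$ we have $r_p(d,k)=(1+o(1))\,\dfrac{d^k}{ek}$ as $k\to\infty$, uniformly in $p$.
\end{cor}

\begin{proof}
The lower bound is \eqref{kochbound}. The maximum of $(dt-1)/t^k$ for $t>0$ is $d^k(k-1)^{k-1}/k^k$. So \eqref{hyp} holds, with $r_i=0$ for $i\neq k$, as soon as $(1-\varepsilon)r_k$ exceeds this number. Apply Theorem \ref{mainTHM} and let $\varepsilon\to0$.
\end{proof}

\section{Appendix}\label{appendix}

Here we check the numerical facts used above. The notation is that of the proof of Theorem \ref{mainTHM2}.

\begin{lem}\label{lemistar}
There is an integer $i_*>1/(3\sigma)$ with $\sigma_{i_*}\geq\exp(-10\,\ell\sigma i_*)$. It satisfies
$$i_*>3m,\qquad C_{i_*}(\ell^3)\geq1,\qquad\delta r_{i_*}\geq d+1 .$$
\end{lem}

\begin{proof}
By \eqref{hyp2} we have $f(3\sigma)>3\sigma$. The terms with $i\leq1/(3\sigma)$ contribute at most $e\sigma$ to this sum. Since $\sum_{i\geq1}e^{-\sigma i}\leq1/\sigma$, we get
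$$\sum_{i>1/(3\sigma)}\sigma_ie^{3\sigma i}>\frac\sigma4\geq\frac{\sigma^2}4\sum_{i\geq1}e^{-\sigma i}.$$
So some $i_*>1/(3\sigma)$ has $\sigma_{i_*}\geq\frac14\sigma^2e^{-4\theta}$, where $\theta=\sigma i_*>1/3$. As $\frac14\sigma^2\geq e^{-3\ell}\geq e^{-9\ell\theta}$, this gives $\sigma_{i_*}\geq e^{-10\ell\theta}$.

We have $i_*>3m$ because $\sigma m=o(1)$. By \eqref{btop},
$$C_{i_*}(\ell^3)\geq\tfrac12\exp\bigl((\tfrac14\ell^2-10\ell)\theta\bigr)\geq1 .$$
Finally $r_{i_*}\geq(de^{-10\ell\sigma})^{i_*}\geq(3/2)^{i_*}$, which tends to infinity with $\ell$.
\end{proof}

\begin{lem}\label{lemcapacity}
For $1\leq u\leq q$ we have $\displaystyle\sum_{i>m}\beta\lfloor C_i(u)/\beta\rfloor\geq u\alpha$.
\end{lem}

\begin{proof}
If $C_i(u)\geq1$ for some $i$, the claim is clear, since $q\alpha+\beta=o(1)$. So assume that $C_i(u)<1$ for all $i$. Then $u<\ell^3$ by Lemma \ref{lemistar}. Put
$$z=\max\{0,\ (1-2\delta)b_u-\alpha\}.$$
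We have $z\leq2\sigma\ell^2$ by \eqref{btop}, and $C_i(u)\geq(1-4\delta)\sigma_ie^{iz}$ for $i>m$.

The terms of $f(z)$ with $i\leq m$ add up to at most $\sigma'e^{mz}=\sigma'+o(\sigma)$.

The terms with $i>\sigma^{-2}$ add up to $o(\sigma)$. If $z=0$ this follows from \eqref{tail}. If $z>0$, then $C_i(u)<1$ gives $\sigma_ie^{iz}\leq2e^{-i\alpha}$, and by \eqref{sizes}
$$\sum_{i>\sigma^{-2}}e^{-i\alpha}\leq\frac2\alpha\exp\Bigl(-\frac1{2\ell\sigma}\Bigr)=o(\sigma).$$

In the range $m<i\leq\sigma^{-2}$, taking integer parts loses at most $\beta\sigma^{-2}=o(\sigma)$ in total. Hence
$$\sum_{i>m}\beta\lfloor C_i(u)/\beta\rfloor\geq(1-4\delta)f(z)-\sigma'-o(\sigma).$$
Now $f(z)\geq\sigma$, $f(z)\geq z/(1-7\delta)$ and $(1-5\delta)(1-2\delta)\geq1-7\delta$. Since $\alpha=o(\sigma)$, it follows that
$$(1-4\delta)f(z)\geq\delta\sigma+\frac{1-5\delta}{1-7\delta}\,z\geq\delta\sigma+b_u-o(\sigma).$$
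As $b_u-\sigma'\geq u\alpha-3\alpha$, the sum is at least $u\alpha+\delta\sigma-o(\sigma)\geq u\alpha$.
\end{proof}

\begin{lem}\label{lemtotal}
Let $i>m$. In degree $i$ there are

{\rm (i)} at most $\delta r_i$ elements {\rm (R2)};

{\rm (ii)} at most $\delta r_i$ elements {\rm (R3)};

{\rm (iii)} at most $(1-3\delta)r_i$ elements {\rm (R4)}.
\end{lem}

\begin{proof}
(i) Only $i=i_*$ is concerned. By Lemma \ref{lemcount}(ii) with $\xi=0$, by \eqref{sizes} and by Lemma \ref{lemistar}, the number is at most
$$d^{i_*}e^{-A(i_*-1-m)}\leq r_{i_*}\exp\bigl((10\ell-\tfrac14\ell^4)\,\sigma i_*\bigr)\leq\delta r_{i_*}.$$

(ii) There are no such elements if $j_i=0$. So let $i>1/(\sigma\ell^3)$; then $i>3m$ and $Ai\geq\ell/2$. Let $i-2m<n\leq i-m$. We apply Markov's inequality and Lemma \ref{lemcount}(ii) with $\xi=e^{-\delta}$, using $j_i-1\leq(1-2\delta)Ai$ and $mA=o(1)$. The proportion of words of length $n$ with fewer than $j_i$ occurrences of members of $\CC$ is then at most
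$$\exp\Bigl(\delta(1-2\delta)Ai-\bigl(\delta-\tfrac12\delta^2\bigr)A(i-3m)\Bigr)\leq e^{-\delta^2Ai}.$$
So there are at most $m\,d^{i-m}e^{-\delta^2Ai}$ pairs $(w,y)$ as in (R3). By \eqref{assigned} and \eqref{btop}, the number of markers of type $i$ is $d^m\beta\,n_i(q)\leq d^m\sigma_ie^{2\sigma\ell^2i}$. The total is at most
$$r_i\,m\exp\bigl((2\ell^2-\tfrac12\delta^2\ell^4)\,\sigma i\bigr)\leq r_i\,\ell^6e^{-\delta^2\ell/4}\leq\delta r_i .$$

(iii) We have $(1+q/H)^q\leq e^{1/q}$. So by \eqref{countR4} and \eqref{assigned} the number is at most
$$d^ie^{1/q}\max_u\ C_i(u)\,e^{-j_ib_u/A}.$$
If $i>1/(\sigma\ell^3)$, then $j_i/A\geq(1-2\delta)i$, and the maximum is at most $(1-4\delta)\sigma_i$. If $i\leq1/(\sigma\ell^3)$, then by \eqref{btop} the maximum is at most $(1-4\delta)\sigma_ie^{2/\ell}$. In both cases the number is at most $(1+o(1))(1-4\delta)r_i\leq(1-3\delta)r_i$.
\end{proof}

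\end{document}
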